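# Finite time implosion for compressible fluids with Ladyzhenskaya viscosity or hyperviscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional barotropic Navier–Stokes equations in which the Newtonian viscosity is replaced by Ladyzhenskaya's power-law stress with exponent $p$, or by Lions's hyperviscosity $(-\Delta)^\alpha$. For incompressible fluids, these modifications yield global strong solutions once $p\ge 11/5$ or $\alpha\ge 5/4$. We prove that this fails for compressible fluids. For every $p\in[2,3)$ and every $\alpha\in[1,3/2)$, we construct smooth data without vacuum, constant outside a compact set, whose density becomes infinite in finite time. The result holds for the isothermal gas and for all adiabatic exponents close to $1$. In the isothermal case the velocity stays bounded. The singularity is modelled on a smooth imploding Euler profile, which we construct without numerical input.

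## 1. Introduction

Let $\rho>0$ and $u$ be the density and velocity of a barotropic fluid in $\mathbb R^3$, governed by

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
\rho(\partial_tu+u\cdot\nabla u)+\tfrac1\gamma\nabla\rho^\gamma=\mathcal V(u),\qquad \gamma\ge1. \tag{1.1}
$$

The viscous force is one of

$$
\mathcal V(u)=\operatorname{div}\big((1+|Du|^2)^{\frac{p-2}2}Du\big), \tag{L}
$$

$$
\mathcal V(u)=-(-\Delta)^\alpha u, \tag{H}
$$

where $Du$ is the symmetric gradient. We call $m=p$, respectively $m=2\alpha$, the *order* of the viscosity. Newtonian fluids have order $2$.

Ladyzhenskaya [14] and Lions [15] proposed (L) and (H) as remedies for the possible breakdown of the Navier–Stokes equations. Both damp large gradients more strongly than a Newtonian stress does, and both succeed for incompressible fluids when $m\ge5/2$. Compressible Newtonian fluids are now known to break down by implosion [19]. It is therefore natural to ask whether the same remedies restore global regularity for (1.1). We show that no order below $3$ is enough. We know of no earlier example of blowup for (1.1) from smooth data without vacuum with a viscosity of order greater than $2$.

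### 1.1. Main result

**Theorem 1.1.** *Let $\mathcal V$ be given by (L) with $2\le p<3$, or by (H) with $1\le\alpha<3/2$. There is $\gamma_*>1$ such that the following holds for each $\gamma\in[1,\gamma_*)$, with some $a\in(1,2)$ and $\theta=1-a(\gamma-1)/2$.*

*For every sufficiently small $T>0$ there are data with $\rho_0>0$ and $(\rho_0-1,u_0)\in C_c^\infty(\mathbb R^3)$ whose solution of (1.1) is smooth on $[0,T)$ and has the following properties, where $\tau=T-t$.*

*(a) Implosion: uniformly on $[0,T)\times\mathbb R^3$,*

$$
\rho\asymp \min\{1,\tau^\theta+|x|\}^{-a/\theta},\qquad |u|\lesssim\min\{1,\tau^\theta+|x|\}^{-(1-\theta)/\theta}.
$$

*In particular $\rho(t,0)\to\infty$, no vacuum forms, and $u$ is bounded if $\gamma=1$.*

*(b) Inviscid asymptotics: there is a smooth self-similar profile $(R,U)$ of the compressible Euler equations such that, locally uniformly in $y$,*

$$
\tau^a\rho(t,\tau^\theta y)\to R(|y|),\qquad \tau^{1-\theta}u(t,\tau^\theta y)\to U(|y|)\frac y{|y|}\qquad(t\to T).
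$$

**Remark 1.2 (Range of exponents).** The theorem includes Ladyzhenskaya's exponents $p=11/5$ and $p=5/2$, and Lions's exponent $\alpha=5/4$. It says nothing about $m\ge3$. The number $\gamma_*$ is not explicit, so we make no claim for $\gamma=7/5$ or $5/3$. For $\gamma=1$ our proof requires $m<a+1$. A smooth radial isothermal profile that crosses the sonic line must have $a<2$, by (3.2) below. Thus $m<3$ is the limit of this mechanism.

**Remark 1.3 (Initial data).** The data are selected by adjusting finitely many parameters. We do not claim that the blowup is stable. See [9] for the instability of the known isentropic implosions.

### 1.2. Related work

**1.2.1. Modified Navier–Stokes equations.** In the incompressible case, (H) is globally regular for $\alpha\ge5/4$ [15]. For (L), weak solutions are unique when $p\ge5/2$ [14], and periodic strong solutions are global when $p\ge11/5$ [17]. In the compressible case the known results include local strong solutions [13] and global generalized solutions [1] for non-Newtonian stresses, and global small solutions for fractional viscosity [16].

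**1.2.2. Implosion.** Merle, Raphaël, Rodnianski and Szeftel [18] constructed smooth imploding Euler profiles for $\gamma>1$, subject to a non-degeneracy condition that they checked numerically. They used these to prove blowup for Newtonian fluids [19]. Further exponents and non-radial data were treated in [4, 20, 5]. Later work covers density-dependent viscosity [6], capillarity [11] and the full system [21]. In all these papers the viscous stress is linear in $\nabla u$. Implosions have also been lifted to the Landau equation [3].

Isothermal implosions were constructed by Jenssen and Tsikkou [12], but they have a weak discontinuity on the sonic cone. The smooth non-isentropic implosions of [8] can have bounded velocity, and their pressure vanishes at the centre.

We borrow several techniques:

- Treating viscosity as a decaying error in self-similar variables, with a topological choice of data, comes from [19].
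- Shooting between consecutive resonances at the sonic point comes from [18, 4].
- Weights adapted to the outgoing flow appear in [7].
- Pairing a bound in a scale-critical weight with decay in a weaker weight is used in [3].

The main new step is the proof that the resonances are non-degenerate. It uses the Blaschke condition for bounded holomorphic functions in place of estimates on Taylor coefficients.

**Organization.** Section 2 introduces the ansatz and reduces Theorem 1.1 to two statements. Section 3 constructs the profile. Section 4 contains the linear estimates, and Section 5 treats the viscous term. The solution is constructed in Section 6. Section 7 records the local theory.

## 2. The self-similar ansatz and the plan of the proof

### 2.1. Euler profiles

Set

$$
h=\frac{\gamma-1}2,\quad \theta=1-ah,\quad \mu=\frac{1-\theta}\theta,\quad \kappa=3\theta-a,\qquad y=\frac x{\tau^\theta},\quad \xi=|y|,\quad s=-\log\tau .
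$$

Consider

$$
\rho_E=\tau^{-a}R(\xi),\qquad u_E=\tau^{\theta-1}U(\xi)\,y/\xi,
$$

and write $S=R^h$ and $W=\theta\xi+U$. The pair $(\rho_E,u_E)$ solves (1.1) with $\mathcal V=0$ exactly when

$$
W\frac{R'}R+W'+\frac{2W}\xi=\kappa,\qquad (1-\theta)U+WU'+S^2\frac{R'}R=0. \tag{2.1}
$$

**Definition 2.1.** A solution of (2.1) with $a>0$ and $\theta\in(\frac12,1]$ is *admissible* if $\rho_E>0$, the fields $\rho_E,u_E$ are smooth on $\mathbb R^3$, and:

- **(A1)** For large $\xi$, $R=\xi^{-a/\theta}\tilde R(\xi^{-1/\theta})$ and $U=\xi^{-\mu}\tilde U(\xi^{-1/\theta})$. Here $\tilde R,\tilde U$ are smooth near $0$, and $\tilde R(0)>0>\tilde U(0)$.
- **(A2)** $U/\xi<0$ and $\min\{W',W/\xi\}>2|S'|$ on $[0,\infty)$.

At length scale $\ell$, the ratio of the viscous force to the inertial force in such a flow is $\ell^\beta$, where

$$
\beta=\frac{a\gamma+1-p}\theta\ \text{ for (L)},\qquad \beta=\frac{a+1}\theta-2\alpha\ \text{ for (H)}. \tag{2.2}
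$$

**Theorem 2.2.** *For every $a_0<2$ there is $\gamma_*>1$ such that each $\gamma\in[1,\gamma_*)$ has an admissible profile with $a\in(a_0,2)$.*

**Theorem 2.3.** *Let $2\le m<3$. If there is an admissible profile with $\beta>0$, then the conclusions of Theorem 1.1 hold with this profile.*

Theorem 1.1 follows by taking $a_0=m-1$. Indeed, $\gamma\ge1$ and $\theta\le1$ give $\beta\ge a+1-m>0$.

### 2.2. The equation for the perturbation

Let $q=(\rho^h-1)/h$, with $q=\log\rho$ if $h=0$. Put $c=1+hq=\rho^h$ and $z=(q,u)$. For $w=(\varphi,v)$ define

$$
Jw=(\operatorname{div}v,\nabla\varphi),\qquad \mathcal B(z,w)=u\cdot\nabla w+c\,Jw,\qquad \mathcal Q(w,w')=v\cdot\nabla w'+h\varphi\,Jw' .
$$

Then (1.1) reads $\partial_tz+\mathcal B(z,z)=(0,\rho^{-1}\mathcal V(u))$.

Fix a smooth cutoff $0\le\vartheta\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Let $\bar z=\vartheta z_E$, where $z_E$ corresponds to $(\rho_E,u_E)$. The perturbation $w=z-\bar z$ satisfies

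$$
\partial_tw+\mathcal B(\bar z,w)+\mathcal Q(w,\bar z)=-\mathcal Q(w,w)-\mathcal R+(0,\rho^{-1}\mathcal V(u)), \tag{2.3}
$$

where $\mathcal R=\partial_t\bar z+\mathcal B(\bar z,\bar z)$ is supported in $1\le|x|\le2$. By (A1), $z_E$ is smooth on that annulus up to $\tau=0$. Hence all derivatives of $\mathcal R$ are uniformly bounded.

### 2.3. Weighted norms

With a constant $A\ge1$ to be fixed in Lemma 4.1, put

$$
\lambda=\tau^\theta(A+\langle y\rangle),\qquad \Lambda=\frac\lambda{1+\lambda},\qquad \mathfrak r=\frac1{\tau\langle y\rangle}.
$$

By (A1), (A2) and $\theta\le1$,

$$
\begin{gathered}
\rho_E\asymp\lambda^{-a/\theta},\qquad |u_E|+c_E\lesssim\lambda^{-\mu},\qquad |Du_E|\asymp\lambda^{-1/\theta}\lesssim\mathfrak r,\\
|\nabla^jz_E|\lesssim_j\lambda^{-\mu-j}\lesssim\mathfrak r\,\lambda^{1-j}\quad(j\ge1).
\end{gathered}\tag{2.4}
$$

For a weight $\ell$ and a number $\delta$, let

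$$
|w|_j^2=\int\ell^{2(j+\mu-\delta)-3}|\nabla^jw|^2dx,\qquad [w]_j^2=\int\mathfrak r\,\ell^{2(j+\mu-\delta)-3}|\nabla^jw|^2dx .
$$

We use two settings, with a large integer $k$.

- The *critical setting* has $(\ell,\delta)=(\Lambda,0)$ and background $\bar z$. Its energy is $\mathcal E=|w|_0^2+|w|_k^2$.
- The *weak setting* has $(\ell,\delta)=(\lambda,\frac12)$ and background $z_E$. If $w=\tau^{\theta-1}f(y)$, then

$$
|w|_0^2+|w|_{k-3}^2=\tau^{-\theta}\|f\|_{\mathcal X}^2,\qquad \|f\|_{\mathcal X}^2:=\sum_{j\in\{0,k-3\}}\int(A+\langle y\rangle)^{2j+2\mu-4}|\nabla^jf|^2dy. \tag{2.5}
$$

We write $\mathcal X$ for the completion of $C_c^\infty$ in this norm.

The weights $\ell$ and $\mathfrak r$ change by bounded factors on balls of radius $\ell/4$. Rescaling the usual inequalities on such balls gives, for any $\eta>0$,

$$
[w]_j^2\le\eta[w]_n^2+C_\eta[w]_0^2\quad(j<n),\qquad |\nabla^jw|\lesssim\ell^{\delta-\mu-j}(|w|_0+|w|_n)\quad(j\le n-2). \tag{2.6}
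$$

The first inequality also holds for $|\cdot|_j$.

### 2.4. Steps of the proof

*Step 1. The isothermal profile.* As $a\uparrow2$, the sonic point passes through infinitely many resonances. If three consecutive resonances are non-degenerate, and a certain separatrix is never analytic between them, a sign argument gives a global smooth profile. The exceptional parameters are zeros of a bounded holomorphic function on a half-plane, so they are sparse.

*Step 2. Linear theory.* A single weighted estimate shows that the linearized Euler flow decays in $\mathcal X$, apart from finitely many directions.

*Step 3. Viscosity.* On each dyadic shell the viscous term is dissipative up to a bounded error. Since $\beta>0$, the sum of these errors is integrable in time. We never need to linearize the stress around the profile.

*Step 4. Conclusion.* Decay in $\mathcal X$ keeps $\mathcal E$ small, and smallness of $\mathcal E$ controls the forcing in $\mathcal X$. Brouwer's theorem deals with the remaining directions.

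**Notation.** We write $\langle y\rangle=(1+|y|^2)^{1/2}$. Constants may depend on the profile, on $\mathcal V$ and on $k$, but never on $t$ or $T$.

## 3. Construction of the Euler profile

### 3.1. The phase portrait

Let

$$
Z=W/\xi,\qquad V=1-W^2/S^2,\qquad g=W',\qquad N=Vg,\qquad \mathsf D=\xi\,\frac{d}{d\xi}.
$$

Eliminating $R'/R$ from (2.1) gives an autonomous system for $(V,Z)$, together with a quadrature for $R$:

$$
\begin{gathered}
N=\kappa-2Z-(1-V)\Big(2\theta-1+\frac{\theta(1-\theta)}Z\Big),\qquad \mathsf DZ=g-Z,\\
\mathsf DV=-\frac{2(1-V)}Z\big(g-h(\kappa-g-2Z)\big),\qquad \mathsf D\log R=\frac{\kappa-g-2Z}Z .
\end{gathered}\tag{3.1}
$$

Conversely, (3.1) makes $(1-V)S^2/W^2$ constant. When this constant is $1$, we recover (2.1).

*The centre.* The point $(V,Z)=(1,\kappa/3)$ is a saddle with eigenvalues $2$ and $-3$. Its unstable manifold is parametrized analytically by $\xi^2$, and depends analytically on $(a,\gamma)$. Normalize it by $1-V=\kappa^2\xi^2/9+O(\xi^4)$ and $R(0)=1$. This gives a solution that is smooth at $y=0$, which we call the *interior solution*.

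*Infinity.* In the variables $(U/\xi,S/\xi)$ the system is analytic near $(0,0)$, with linear part $-\theta^{-1}\mathrm{Id}$. There are no resonances, so it can be linearized analytically, also in the parameters. Along an orbit tending to $(0,0)$, both variables are therefore analytic functions of $\xi^{-1/\theta}$. Such an orbit satisfies (A1), except possibly for the sign of $\tilde U(0)$.

Until the last step of Section 3.4 we take $\gamma=1$ and $a=2-\varepsilon$, with $0<\varepsilon<2$. Then $S=\theta=1$, and

$$
(1-W^2)W'=1+\varepsilon-W^2-2W/\xi. \tag{3.2}
$$

Put $P=V+\varepsilon$, so that $N=P-2Z$. Multiplying the vector field (3.1) by $VZ$ gives

$$
\dot V=-2(1-V)N,\qquad \dot Z=Z(N-VZ). \tag{3.3}
$$

Viewed as graphs $g(V)$, the orbits solve

$$
4(1-V)Vg\,\frac{dg}{dV}=\big(4(1-V)+2P(1+V)\big)g-P^2-(4-2V+V^2)g^2. \tag{3.4}
$$

The *sonic point* $(V,Z)=(0,\varepsilon/2)$ corresponds to $W=1$ and $\xi=2/\varepsilon$. It is a stable node of (3.3). Its eigenvalues are $-2g_\pm$ and its eigendirections are $N=g_\pm V$, where

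$$
4g_\pm^2-(4+2\varepsilon)g_\pm+\varepsilon^2=0,\qquad 0<g_-<\varepsilon/2<g_+ .
$$

Set $\nu=g_+/g_--1$. Then $(1+\nu)^{1/2}+(1+\nu)^{-1/2}=1+2/\varepsilon$. So $\nu$ decreases from $\infty$ to $0$ on $(0,2)$, and $\nu\sim4/\varepsilon^2$ as $\varepsilon\to0$.

**Lemma 3.1.** *The set $\mathcal G=\{-\varepsilon<V<1,\ V\ne0,\ 0<g<Z\}$ is forward invariant for (3.3). Every orbit in $\mathcal G$ tends to the sonic point with $g\to g_-$. The interior solution lies in $\mathcal G$.*

*Proof.* In $\mathcal G$, the value of $Z$ lies between $P/2$ and $P/(2+V)$. On the boundary $g=0$ we have $\dot g=2Z^2>0$. On the boundary $g=Z$ we have $Z=P/(2+V)<1$, and

$$
(g-Z)^{\cdot}=-2Z(1-Z)(1-V)<0 .
$$

Also $\dot V=-2(1-V)gV$, so $|V|$ decreases. This proves invariance. The limit set of an orbit is an invariant subset of $\{N=0\}$, hence is the sonic point. Since $g<Z\to\varepsilon/2<g_+$, the limiting slope is $g_-$.

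Expanding (3.1) at the centre gives

$$
g-Z=\tfrac25\big(\tfrac\kappa3-1\big)(1-V)+O\big((1-V)^2\big).
$$

As $\kappa=1+\varepsilon<3$, the interior solution starts in $\mathcal G$. ∎

We denote its graph by $g_{\rm in}(V)$, $0<V<1$.

### 3.2. The exterior separatrix

Substituting $g=\dfrac{P^2G}{4(1-V)}$ in (3.4) gives

$$
\frac{VP^2}{4(1-V)}\frac{dG}{dV}=1-\frac1G+P\,E, \tag{3.5}
$$

where

$$
E=\frac{1+V}{2(1-V)}-G\Big(\frac V{2(1-V)}+\frac{(4+2V+V^2)P}{16(1-V)^2}\Big).
$$

We now allow $\varepsilon$, $P$ and $G$ to be complex. Fix a small absolute constant $p_0$. A piecewise $C^1$ path $P(\sigma)$ is *progressive* if $0<|P|\le p_0$, $0<|V|\le3$, $|1-V|\ge\frac12$, and

$$
\varpi:=\frac{4(1-V)}{VP^2}\frac{dP}{d\sigma}\quad\text{satisfies}\quad |\arg\varpi|\le\frac\pi3,\qquad 0<\inf|\varpi|\le\sup|\varpi|<\infty .
$$

Let $\mathbb D=\{|G-1|\le\frac1{10}\}$.

**Lemma 3.2.** *Along a progressive path, $\mathbb D$ is invariant for (3.5) as $\sigma$ decreases. If the path is defined for all $\sigma\ge0$, exactly one solution stays in $\mathbb D$. This solution is holomorphic in $\varepsilon$ if the path is, provided the bounds on $\varpi$ are locally uniform.*

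*Proof.* With $H=G-1$, the equation is $H'=\varpi\big(H/(1+H)+PE\big)$. On $|H|=\frac1{10}$ we have $|\arg(\varpi/(1+H))|<1.2<\pi/2$. Hence $(|H|^2)'>0$ there if $p_0$ is small, which proves invariance.

The solutions that stay in $\mathbb D$ are the fixed points of

$$
H(\sigma)=\int_\sigma^\infty e^{-\int_\sigma^{\sigma'}\varpi}\,\varpi\,\Big(\frac{H^2}{1+H}-PE\Big)d\sigma' .
$$

The kernel has $L^1$ norm at most $2$. For $|H|\le\frac1{10}$, the function $H^2/(1+H)$ is bounded by $\frac1{90}$ and has Lipschitz constant less than $0.3$. For small $p_0$ the map is therefore a contraction of $\{\|H\|_\infty\le\frac1{10}\}$. Its iterates are holomorphic in $\varepsilon$. ∎

For real $\varepsilon\in(0,2)$, apply the lemma to $P=p_1/(1+\sigma)$ with $p_1$ small. This path remains progressive for nearby complex $\varepsilon$. We obtain a real solution of (3.4) for small $P>0$, analytic in $\varepsilon$ and independent of $p_1$.

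It satisfies $0<g\lesssim P^2$ and $Z\ge P/2$, so it lies in $\mathcal G$. By Lemma 3.1 it extends to a graph $g_{\rm sep}(V)$, $-\varepsilon<V<0$, with limit $g_-$ at $V=0$. We call it the *separatrix*. In the original variables it is a solution $W_{\rm sep}$ of (3.2) on $(2/\varepsilon,\infty)$, increasing from $1$ to $\sqrt{1+\varepsilon}$.

**Lemma 3.3.** *Let $\varepsilon<1$. Suppose that a solution $W$ leaves the sonic point with $g>g_{\rm sep}$ for small $V<0$. Then it exists for all $\xi>2/\varepsilon$, and*

$$
W'>0,\qquad U\le2-2/\varepsilon<0,\qquad \lim_{\xi\to\infty}U/\xi=0 .
$$

*Proof.* At fixed $V<0$, a larger $g$ means a larger $Z$, hence a smaller $\xi$. So $W>W_{\rm sep}>1$ initially, and this persists by uniqueness. The right side of (3.2) decreases in $W$ and is negative on $W_{\rm sep}$. Hence $W'>0$.

By (3.2), $U'=(2Z-\varepsilon)/(W^2-1)$. Wherever this is positive, $W^2-1\ge\xi^2(Z^2-\varepsilon^2/4)$ gives $U'\le2/(\varepsilon\xi^2)$. Integrating from $U(2/\varepsilon)=1-2/\varepsilon$ proves the bound on $U$. Thus $W\le\xi$, and the solution is global.

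Suppose $W$ were bounded. Then (3.2) would force $W\to\sqrt{1+\varepsilon}$, and so $W-W_{\rm sep}\to0$. But $(2W/\xi-\varepsilon)/(W^2-1)$ increases in $W$ near $\sqrt{1+\varepsilon}$ when $\xi$ is large. So the positive difference $W-W_{\rm sep}$ would eventually increase, a contradiction. Hence $W\to\infty$ and $U'\to0$. ∎

### 3.3. Regularity at the sonic point

Near $(0,g_-)$, equation (3.4) has the form $V\,dg/dV=\Phi(V,g)$. Here $\Phi$ is analytic, $\Phi(0,g_-)=0$, and $\partial_g\Phi(0,g_-)=\nu$.

We use the Poincaré–Dulac theorem with parameters [2] in the following form. Fix $\varepsilon_*\in(0,2)$. There is a real analytic local coordinate $\mathsf z=\mathsf z(V,g,\varepsilon)$, vanishing at $(0,g_-)$ and increasing in $g$, in which the equation becomes

$$
V\frac{d\mathsf z}{dV}=\nu\mathsf z+\mathsf b(\varepsilon)V^j . \tag{3.6}
$$

If $\nu(\varepsilon_*)$ is an integer, then $j=\nu(\varepsilon_*)$ and $\mathsf b$ is analytic. Otherwise the last term is absent. (The divisor of the monomial $V^i\mathsf z^l$ is $i+(l-1)\nu$. For all the monomials removed, its modulus is locally uniformly $\gtrsim i+l$.)

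For non-integer $\nu$, the solutions on either side of $V=0$ are

$$
\mathsf z=\frac{\mathsf b\,V^j}{j-\nu}+\mathrm{const}\cdot|V|^\nu . \tag{3.7}
$$

Exactly one of them is analytic, and we denote it by $g_{\rm an}$. For $\nu=j$ the solutions are $V^j(\mathrm{const}+\mathsf b\log|V|)$. Define

$$
\mathcal Z=\{\varepsilon\in(0,2):\ g_{\rm sep}\text{ extends analytically across }V=0\}.
$$

At a resonance $\nu=j$, we have $\varepsilon\in\mathcal Z$ if and only if $\mathsf b=0$.

**Lemma 3.4.** *The set $\mathcal Z$ contains no interval.*

*Proof.* Fix a small $r>0$. By (3.7), near a resonant $\varepsilon_*$ the set $\mathcal Z$ is the zero set of the analytic function $(j-\nu)\mathsf z_{\rm sep}(-r)-\mathsf b\,(-r)^j$. Near any other $\varepsilon_*$ it is the zero set of $\mathsf z_{\rm sep}(-r)$. So the interior of $\mathcal Z$ is both open and closed in $(0,2)$, and it suffices to find one point outside $\mathcal Z$.

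Insert $g=g_-+g_1V+\cdots$ in (3.4). The terms of order $V$ give

$$
(4+2\varepsilon-12g_-)\,g_1=2(1-g_-)(g_-+\varepsilon).
$$

The right side is positive. When $\nu=1$, the left side vanishes, because $4+2\varepsilon=4(g_++g_-)=12g_-$. This value of $\varepsilon$ is not in $\mathcal Z$. ∎

**Proposition 3.5.** *For some $\varepsilon_1>0$,*

$$
\sum_{\varepsilon\in\mathcal Z,\ \varepsilon<\varepsilon_1}\varepsilon^2<\infty .
$$

*Proof.* Fix a small $P_0>0$ and let $L=2/P_0^2$. Take $\varepsilon$ in the sector $|\arg\varepsilon|<\pi/4$, $0<|\varepsilon|<\varepsilon_0$, with $\varepsilon_0\ll P_0$. Put $K=4/\varepsilon^2$ and $\zeta=\varepsilon/P$.

*Step 1. Two progressive paths.* Consider

$$
\frac{dP}{d\Theta}=\frac{VP^2}4,\qquad P(\Theta_0)=P_0,\qquad \Theta_0:=K\big(\zeta+\log(1-\zeta)\big)\Big|_{P=P_0}=-L+O(\varepsilon).
$$

The solution never takes the equilibrium values $0$ and $\varepsilon$. It satisfies

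$$
(1-\zeta)e^\zeta=e^{\Theta/K}. \tag{3.8}
$$

If $|P|=4P_0$ at some point, then $|K(\zeta+\log(1-\zeta))|\le|K||\zeta|^2=L/8$ there. By (3.8), $\Theta$ is then within $L/8$ of $2\pi iK\mathbb Z$. Consequently, $P$ continues with $|P|<4P_0$ along every path from $\Theta_0$ that keeps a distance $L/2$ from $2\pi iK\mathbb Z$.

Define two paths starting at $\Theta_0$ by

$$
\Theta_\pm'(\sigma)=(1\pm i)L\quad(0\le\sigma\le1),\qquad \Theta_\pm'(\sigma)=1/\varepsilon\quad(\sigma>1).
$$

Their distance from $0$ is at least $L/\sqrt2-O(\varepsilon)$. The direction $1/\varepsilon$ makes an angle of at least $\pi/4$ with $\pm iK$. So their distance from the other points of $2\pi iK\mathbb Z$ is at least $\sqrt2\pi|K|-2L$.

Along both paths $\varpi=(1-V)\Theta_\pm'$, with $V$ small and $|\arg\Theta'_\pm|\le\pi/4$. The resulting paths in the $P$-plane are therefore progressive, and they are holomorphic in $\varepsilon$. Let $G_\pm$ be the solutions given by Lemma 3.2. Then

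$$
\mathfrak d(\varepsilon)=(G_+-G_-)\big|_{\sigma=0}
$$

is holomorphic and bounded in the sector.

*Step 2. For real $\varepsilon$, we have $\mathfrak d(\varepsilon)=0$ if and only if $\varepsilon\in\mathcal Z$.* In this case $G_-=\overline{G_+}$. Let

$$
\Omega=\big\{0\le\operatorname{Im}\Theta\le\pi K,\quad \operatorname{Im}\Theta\ge\min\{L,\operatorname{Re}\Theta-\Theta_0\}\big\}.
$$

This region is simply connected and keeps a distance $L/2$ from $2\pi iK\mathbb Z$. So $P$ is holomorphic on it.

The bottom half-line $(-\infty,\Theta_0]$ corresponds to $0<V\le P_0-\varepsilon$. By (3.8), $V\sim\varepsilon e^{\Theta/K-1}$ as $\operatorname{Re}\Theta\to-\infty$. Thus the far left part of $\Omega$ corresponds to a punctured upper half-neighbourhood of $V=0$. The top line corresponds to $-\varepsilon<V<0$.

The top line is progressive, so the separatrix takes values in $\mathbb D$ along it. Each point of $\Omega$ is reached from the top line by a segment in $\Omega$ with direction $-(1+i)$. Along such a segment $\mathbb D$ is invariant, by Lemma 3.2. Hence the separatrix continues to a holomorphic solution $G:\Omega\to\mathbb D$. The path $\Theta_+$ lies in $\Omega$, so $G=G_+$ along it by uniqueness.

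It follows that $\mathfrak d(\varepsilon)=0$ exactly when $G(\Theta_0)$ is real. Since the equation is real, this holds exactly when $G$ is real on the whole bottom half-line. In that case Schwarz reflection gives a bounded holomorphic function on a punctured disc around $V=0$, and so $\varepsilon\in\mathcal Z$. Conversely, an analytic extension of $g_{\rm sep}$ is real for small $V>0$.

*Step 3. Counting zeros.* By Step 2 and Lemma 3.4, $\mathfrak d\not\equiv0$. As a function of $K$, it is bounded and holomorphic in the half-plane $\operatorname{Re}K>4/\varepsilon_0^2$. By the Blaschke condition, its large real zeros satisfy $\sum1/K<\infty$. This is the claim. ∎

### 3.4. Proof of Theorem 2.2

*The case $\gamma=1$.* Recall that $\nu\sim4/\varepsilon^2$, and that the harmonic series diverges. By Proposition 3.5, there are therefore arbitrarily large integers $n$ such that no $\varepsilon\in\mathcal Z$ has $\nu(\varepsilon)\in[n,n+2]$. Fix one so large that $\varepsilon<\min\{1,2-a_0\}$ on this range.

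For non-integer $\nu\in(n,n+2)$, define

$$
\mathsf s_+=\operatorname{sign}(g_{\rm an}-g_{\rm in})\ \text{ for small }V>0,\qquad 
\mathsf s_-=\operatorname{sign}(g_{\rm an}-g_{\rm sep})\ \text{ for small }V<0 .
$$

By (3.7), each sign is well defined, and is locally constant where it is nonzero. By the choice of $n$, $\mathsf s_-$ never vanishes, and $\mathsf b\ne0$ at each $j\in\{n,n+1,n+2\}$.

As $\nu\to j$, the values $\mathsf z_{\rm in}(r)$ and $\mathsf z_{\rm sep}(-r)$ stay bounded, while $\mathsf b/(j-\nu)$ diverges. So for $\nu$ near $j$,

$$
\mathsf s_+=\operatorname{sign}\frac{\mathsf b}{j-\nu},\qquad \mathsf s_-=(-1)^j\mathsf s_+ . \tag{3.9}
$$

Thus $\mathsf s_-$ changes sign across $\nu=n+1$. It therefore equals $+1$ throughout one of the intervals $(n,n+1)$ and $(n+1,n+2)$. The endpoints of that interval have opposite parity, so by (3.9) $\mathsf s_+$ takes opposite values near them.

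Choose a compact subinterval $I$ with opposite values of $\mathsf s_+$ at its ends. Then $\mathsf s_+=0$ somewhere in $I$. At any such parameter, the interior solution continues analytically through the sonic point. It is analytic in $\xi$ as well, because $\mathsf DV=-2g_-/Z\neq0$ there.

Since $\mathsf s_-=+1$, Lemma 3.3 applies outside the sonic point. In particular the orbit tends to the node at infinity, and $\tilde U(0)<0$. Inside, Lemma 3.1 gives $0<W'<Z\le\kappa/3<1$ for $0<\xi<2/\varepsilon$. Since $S\equiv1$, the profile is admissible.

*The case of $\gamma$ close to $1$.* Keep $a=2-\varepsilon$, with $\varepsilon$ in the compact interval corresponding to $I$. The field (3.1), multiplied by $VZ$, is analytic in $(\varepsilon,\gamma)$ and still vanishes at $V=N=0$. This point remains a non-resonant node, so (3.6) holds with $\gamma$ as a further parameter.

The interior solution is continuous in $\gamma$. Hence $\mathsf s_+$ still has opposite values at the two ends, and it vanishes at some $\varepsilon(\gamma)$. As $\gamma\to1$, every limit point of $\varepsilon(\gamma)$ gives an admissible isothermal profile. It remains to see that admissibility is an open condition.

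The solutions converge in $C^2$ on each interval $[0,\Xi]$, so (A2) holds there for $\gamma$ near $1$. For large fixed $\Xi$, the orbit has entered a small neighbourhood of the node at infinity. There $W'$ and $W/\xi$ are close to $\theta$, and $S'$ is close to $0$. In linearizing coordinates the orbits are rays, so $U/S$ stays close to the negative limit of the isothermal profile. This gives (A1), and (A2) for $\xi\ge\Xi$. ∎

## 4. Linear stability estimates

From now on we fix an admissible profile with $\beta>0$. We put

$$
b=\tfrac\theta2\min\{\beta,1\}.
$$

### 4.1. The weighted energy estimate

**Lemma 4.1.** *There are $A$ and $k_0$ with the following property. Work in either setting of Section 2.3, with background $z_*$, and let $n\ge k_0$. If $\partial_tw+\mathcal B(z_*,w)+\mathcal Q(w,z_*)=F$, then*

$$
\frac12\frac d{dt}\big(|w|_0^2+|w|_n^2\big)\le-[w]_n^2+C[w]_0^2+C\tau^{\theta-1}\big(|w|_0^2+|w|_n^2\big)+\langle F,w\rangle .
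$$

*Here $\langle\cdot,\cdot\rangle$ is the inner product of $|\cdot|_0^2+|\cdot|_n^2$. In the weak setting the term with $\tau^{\theta-1}$ is absent.*

*Proof.* Begin with the weak setting, and let $e=n+\mu-\delta-\frac32$. Apply $\nabla^n$, multiply by $\lambda^{2e}\nabla^nw$, and integrate by parts in the symmetric principal part. Apart from $F$, the quantity $\frac12\frac d{dt}|w|_n^2$ is at most

$$
\int\Big(e\,\frac{\partial_t\lambda+u_E\cdot\nabla\lambda+c_E|\nabla\lambda|}\lambda+n\Gamma+C_0\mathfrak r\Big)\lambda^{2e}|\nabla^nw|^2+C_n\sum_{j<n}[w]_j[w]_n . \tag{4.1}
$$

We have used (2.4), and $C_0$ is independent of $n$.

The term $n\Gamma$ comes from one derivative falling on the coefficients of $\mathcal B$. The eigenvalues of $\nabla u_E$ are $U'/\tau$ and $U/(\xi\tau)$. The terms with $\nabla c_E$ are at most $(1+\sqrt3)\,n|\nabla c_E||\nabla^nv||\nabla^n\varphi|$. So we may take

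$$
\tau\Gamma=\theta-\min\{W',W/\xi\}+2|S'| .
$$

By (A2), $\tau\Gamma<\theta$ everywhere. By (A1), $\tau\Gamma\lesssim\langle y\rangle^{-1}$. Hence $\tau\Gamma\le\theta A_0/(A_0+\langle y\rangle)$ for some $A_0>0$.

Let $A_1=\theta^{-1}\sup S$. Since $U\le0$,

$$
\tau\,\frac{\partial_t\lambda+u_E\cdot\nabla\lambda+c_E|\nabla\lambda|}\lambda\le-\frac{\theta(A-A_1)}{A+\langle y\rangle}.
$$

Choose $A=(1+A_0)(1+A_1)$. Then for $Y\ge1$,

$$
\frac{A_0}{A_0+Y}-\frac{A-A_1}{A+Y}=\frac{A_0A_1-(1+A_0A_1)Y}{(A+Y)(A_0+Y)}\le-\frac{c_1}Y,\qquad c_1>0 .
$$

As $|e-n|\le2$, the bracket in (4.1) is at most $-(\theta c_1n-C)\mathfrak r$, with $C$ independent of $n$. For $n\ge k_0$ it is at most $-2\mathfrak r$. The sum over $j<n$ is absorbed using (2.6). At order zero, the same integration by parts gives $C[w]_0^2$.

In the critical setting, $\partial\log\Lambda=(1-\Lambda)\,\partial\log\lambda$ for every first derivative $\partial$. For $|x|\le1$ this changes the bracket by $O(\Lambda\mathfrak r)=O(\tau^{\theta-1})$. For $|x|\ge1$, both $\mathfrak r$ and all terms in the bracket are $O(\tau^{\theta-1})$. The same argument therefore applies. ∎

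We fix $k=\max\{k_0+3,12\}$.

### 4.2. Splitting of the semigroup

Consider the equation of Lemma 4.1 with $z_*=z_E$ and $F=0$. It is symmetric hyperbolic with smooth coefficients, so it preserves $C_c^\infty$. Under $w=\tau^{\theta-1}f(s,y)$ it becomes an autonomous equation $\partial_sf=\mathcal Lf$. By Lemma 4.1, it defines a strongly continuous semigroup $e^{s\mathcal L}$ on $\mathcal X$.

**Proposition 4.2.** *There are $\omega\in(0,b)$, $\omega'>0$, a finite rank projection $\Pi$ commuting with $e^{s\mathcal L}$, and a Euclidean norm $|\cdot|$ on its range, such that*

$$
\|e^{s\mathcal L}(1-\Pi)\|_{\mathcal X\to\mathcal X}\lesssim e^{-(\omega+\omega')s},\qquad (\mathcal L\mathbf e,\mathbf e)\ge(\omega'-\omega)|\mathbf e|^2\quad(\mathbf e\in\operatorname{Ran}\Pi).
$$

*Moreover, $\Pi$ has a linear right inverse $\iota:\operatorname{Ran}\Pi\to C_c^\infty$.*

*Proof.* Let $\mathcal Y=L^2(\langle y\rangle^{2\mu-5}dy)$. The embedding $\mathcal X\subset\mathcal Y$ is compact, by Rellich's theorem and the gain in the weight. The energy identity at order zero shows that $e^{s\mathcal L}$ is bounded on $\mathcal Y$, locally uniformly in $s$. Hence Lemma 4.1 and (2.5) give

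$$
\|e^{s\mathcal L}f\|_{\mathcal X}\le e^{-\theta s/2}\|f\|_{\mathcal X}+C(s)\|f\|_{\mathcal Y}.
$$

Hennion's theorem [10] states that a bounded operator $\mathsf T$ satisfying $\|\mathsf T^nf\|_{\mathcal X}\le r^n\|f\|_{\mathcal X}+C_n\|f\|_{\mathcal Y}$ for all $n$, with $\mathcal X\subset\mathcal Y$ compact, has essential spectral radius at most $r$. So the spectrum of $e^{\mathcal L}$ outside the circle of radius $e^{-\theta/2}$ consists of isolated eigenvalues of finite multiplicity.

Since $b\le\theta/2$, we can choose $\omega\in(0,b)$ so that the circle of radius $e^{-\omega}$ misses the spectrum. Let $\Pi$ be the Riesz projection for the spectrum outside this circle. The first estimate follows from the spectral radius formula. On $\operatorname{Ran}\Pi$, the generator is a matrix whose eigenvalues have real part greater than $-\omega$. This gives the second estimate in a suitable inner product.

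Finally, $\Pi(C_c^\infty)$ is dense in the finite-dimensional range, hence equal to it. ∎

## 5. Estimates of the viscous term

**Proposition 5.1.** *There is $\eta_0>0$ such that, whenever $\mathcal E\le\eta_0^2$, the term $F_{\mathcal V}=(0,\rho^{-1}\mathcal V(u))$ satisfies*

$$
\langle F_{\mathcal V},w\rangle\le C\tau^{b-1}\qquad\text{in the critical setting, with }n=k, \tag{5.1}
$$

$$
|\vartheta(2\cdot)F_{\mathcal V}|_0+|\vartheta(2\cdot)F_{\mathcal V}|_{k-3}\le C\tau^{b-1-\theta/2}\qquad\text{in the weak setting}. \tag{5.2}
$$

*Proof.* *Step 1. Dyadic rescaling.* Fix $t$. Let $\lambda_j=2^{-j}$ for $0\le j\le j_*$, where $\lambda_{j_*}\asymp\tau^\theta$. Let $\mathcal A_j=\{\lambda_j/2\le|x|\le2\lambda_j\}$, dropping the upper bound for $j=0$ and the lower bound for $j=j_*$. Then $\Lambda\asymp\lambda_j$ on $\mathcal A_j$.

Choose cutoffs $\chi_j$ supported in $\mathcal A_j$, with $\sum\chi_j^2=1$ and $|\nabla^i\chi_j|\lesssim\lambda_j^{-i}$. Put

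$$
u_j(x)=\lambda_j^\mu u(\lambda_jx),\qquad \rho_j(x)=\lambda_j^{a/\theta}\rho(\lambda_jx),\qquad \Omega_j=\lambda_j^{-1}\bigcup_{|i-j|\le3}\mathcal A_i .
$$

Rescale $v$ and $\bar u$ in the same way as $u$. The energy $\mathcal E^{1/2}$ controls the $H^k(\Omega_j)$ norm of $\lambda_j^\mu w(\lambda_j\cdot)$. So by (2.4) and (2.6), for small $\eta_0$ and uniformly in $j$,

$$
\begin{gathered}
\|u_j\|_{H^k(\Omega_j)}+\|\nabla\rho_j\|_{H^{k-1}(\Omega_j)}\lesssim1,\qquad |u_j(x)|\lesssim1+|x|^{-\mu}\ \text{ on }\mathbb R^3,\\
\rho_j\asymp1\quad\text{and}\quad\lambda_j^{2/\theta}+|Du_j|^2\asymp1\ \text{ on }\Omega_j .
\end{gathered}\tag{5.3}
$$

For the last lower bound, either $\lambda_j\asymp1$, or the region lies in $|x|\le1$ and (2.4) applies. By (2.2),

$$
(\rho^{-1}\mathcal V(u))(\lambda_jx)=\lambda_j^{\beta-\mu-1/\theta}\,\rho_j^{-1}\mathcal V_j,
$$

where $\mathcal V_j=-(-\Delta)^\alpha u_j$ in case (H). In case (L),

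$$
\mathcal V_j=\operatorname{div}\mathbb S_j(Du_j),\qquad \mathbb S_j(D)=(\lambda_j^{2/\theta}+|D|^2)^{\frac{p-2}2}D .
$$

Let $\tilde\chi$ be the rescaling of $\sum_{|i-j|\le2}\chi_i^2$, and put $\tilde u=\tilde\chi u_j$. The function $\tilde\chi$ equals $1$ on a fixed neighbourhood of $\lambda_j^{-1}\mathcal A_j$.

In case (H), on this set $(-\Delta)^\alpha(u_j-\tilde u)$ is an integral against a multiple of $|x-x'|^{-3-2\alpha}$, away from the diagonal. By (5.3) and $\mu<1$, it is bounded there in every Sobolev norm.

In case (L), (5.3) shows that $\mathbb S_j$ has uniformly bounded derivatives on the range of $Du_j$. It also shows that $\mathbb S_j'$ is uniformly positive definite on symmetric matrices.

Since $m<3$, in both cases $\rho_j^{-1}\mathcal V_j$ is bounded in $H^{k-3}(\lambda_j^{-1}\mathcal A_j)$. Also, for $\delta\ge0$,

$$
\sum_j\lambda_j^{\beta-1/\theta-\delta}\le\sum_j\lambda_j^{(b-1)/\theta-\delta}\lesssim\tau^{b-1-\theta\delta}. \tag{5.4}
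$$

This proves (5.2), and it bounds the part of order zero in (5.1).

*Step 2. The top order on one shell.* The remaining part of (5.1) equals $\sum_j\lambda_j^{\beta-1/\theta}I_j$, where

$$
I_j=\int\psi^2\,\nabla^kv_j\cdot\nabla^k(\rho_j^{-1}\mathcal V_j),\qquad \psi=\big(\chi_j(\Lambda/\lambda_j)^{k+\mu-3/2}\big)(\lambda_j\cdot).
$$

Let $\varsigma=1$ in case (L) and $\varsigma=\alpha$ in case (H). Define

$$
M_r=1+\|\tilde u\|_{H^{k+r}},\qquad \mathcal D_j=\|\chi_j(\lambda_j\cdot)\nabla^ku_j\|_{H^\varsigma}^2 .
$$

By interpolation, $M_r\lesssim M_\varsigma^{r/\varsigma}$ for $0\le r\le\varsigma$. We claim that for every $\eta>0$,

$$
I_j\le-c\,\mathcal D_j+\eta M_\varsigma^2+C_\eta . \tag{5.5}
$$

Write $v_j=u_j-\bar u_j$. The background $\bar u_j$ is bounded in every $H^N(\Omega_j)$, so its contribution is $O(1)$ after $k$ integrations by parts. We may thus replace $\nabla^kv_j$ by $\mathsf F=\nabla^k\tilde u$. By Step 1, we may also replace $u_j$ by $\tilde u$ in $\mathcal V_j$, at a cost $O(1)$.

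Put $\phi=\psi\rho_j^{-1/2}$. Then $\phi$ is bounded, and $\nabla\phi$ is bounded in $H^{k-1}$. The Leibniz rule and the algebra property of $H^{k-2}$ give

$$
I_j=\int\phi^2\,\mathsf F\cdot\nabla^k\mathcal V_j+k\int\psi^2\,\mathsf F\cdot\big(\nabla\rho_j^{-1}\otimes\nabla^{k-1}\mathcal V_j\big)+O\big(1+\|\mathcal V_j\|_{H^{k-2}(\lambda_j^{-1}\mathcal A_j)}\big). \tag{5.6}
$$

*Case (H).* The last term in (5.6) is $O(M_{2\alpha-2})$. By the duality of $H^\alpha$ and $H^{-\alpha}$, the second is $O(M_\alpha M_{\alpha-1})$.

The commutator $[\phi,(-\Delta)^\alpha]$ maps $H^{\alpha-1}$ to $H^{-\alpha}$. This follows on the Fourier side from Young's inequality and

$$
\big||\mathsf p|^{2\alpha}-|\mathsf p'|^{2\alpha}\big|\lesssim|\mathsf p-\mathsf p'|\,(|\mathsf p|+|\mathsf p'|)^{2\alpha-1}.
$$

So the first term in (5.6) equals $-\|\phi\mathsf F\|_{\dot H^\alpha}^2+O(M_\alpha M_{\alpha-1})$. All the errors are $O(M_\alpha^{2-1/\alpha})$. Since $\|\phi\mathsf F\|^2_{\dot H^\alpha}\ge c\mathcal D_j-C$, we obtain (5.5).

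*Case (L).* The last term in (5.6) is $O(1)$. On the support of $\psi$, the chain rule and (5.3) give

$$
\nabla^k\mathbb S_j(Du_j)=\mathbb S_j'(Du_j)D\mathsf F+O_{L^2}(1).
$$

Hence the second term in (5.6) is $O(M_1)$. After one integration by parts, the first is at most $-c\|\phi D\mathsf F\|_{L^2}^2+CM_1$. Korn's inequality for $\phi\mathsf F$ gives $\|\phi D\mathsf F\|_{L^2}^2\ge c\mathcal D_j-C$, and (5.5) follows.

*Step 3. Summation.* The partition of unity and (5.3) give $M_\varsigma^2\lesssim1+\sum_{|i-j|\le4}\mathcal D_i$. The factors $\lambda_j^{\beta-1/\theta}$ of neighbouring shells are comparable. So for small $\eta$, the terms $\eta M_\varsigma^2$ are absorbed when we sum (5.5). What remains is bounded by (5.4), which proves (5.1). ∎

## 6. Construction of the blowup solution

### 6.1. A priori estimates

Localize the perturbation by setting

$$
\tilde w=\vartheta(2x)\,w=\tau^{\theta-1}f(s,y).
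$$

**Lemma 6.1.** *After decreasing $\eta_0$, the following holds as long as $\mathcal E\le\eta_0^2$:*

$$
\frac{d\mathcal E}{ds}\le C\|f\|_{\mathcal X}^2+Ce^{-bs}, \tag{6.1}
$$

$$
\|\partial_sf-\mathcal Lf\|_{\mathcal X}\le C\mathcal E^{1/2}\|f\|_{\mathcal X}+Ce^{-bs}. \tag{6.2}
$$

*Proof.* Apply Lemma 4.1 to (2.3) in the critical setting. In $\langle\mathcal Q(w,w),w\rangle$, integrate by parts in the terms with $k+1$ derivatives, which are symmetric. In every other term, one factor carries at most $k-2$ derivatives and is estimated by (2.6). Since $\Lambda^{-1-\mu}\lesssim\mathfrak r+1$,

$$
|\langle\mathcal Q(w,w),w\rangle|\lesssim\mathcal E^{1/2}\big([w]_k^2+[w]_0^2+\mathcal E\big).
$$

The first term on the right is absorbed if $\eta_0$ is small. The residual $\mathcal R$ contributes $O(1)$, and the viscous term is bounded by (5.1). Splitting the integral at $|x|=\frac12$ gives

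$$
[w]_0^2\lesssim\tau^{-1}\|f\|_{\mathcal X}^2+\tau^{\theta-1}\mathcal E .
$$

Since $b<\theta$ and $ds=dt/\tau$, this proves (6.1).

On the support of $\tilde w$ we have $\bar z=z_E$ and $\mathcal R=0$. Therefore

$$
\partial_t\tilde w+\mathcal B(z_E,\tilde w)+\mathcal Q(\tilde w,z_E)=-\mathcal Q(\tilde w,w)+\vartheta(2x)F_{\mathcal V}+\mathcal C .
$$

The commutator $\mathcal C$ is a smooth bounded multiple of $w$, supported in $\frac12\le|x|\le1$.

We measure the right side in $|\cdot|_0+|\cdot|_{k-3}$, in the weak setting. For $1\le j\le k-2$ and $|x|\le1$, (2.6) gives $|\nabla^jw|\lesssim\mathcal E^{1/2}\tau^{-1}\lambda^{1-j}$. So the first term is $O(\mathcal E^{1/2}\tau^{-1-\theta/2}\|f\|_{\mathcal X})$. The second is bounded by (5.2), and the third is $O(1)$. By (2.5), multiplying these bounds by $\tau^{1+\theta/2}$ gives (6.2). ∎

### 6.2. Proof of Theorem 2.3

*Step 1. Initial data.* Let $s_0=-\log T$. For $\mathbf e$ in the closed unit ball of $\operatorname{Ran}\Pi$, take

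$$
w(0,x)=T^{\theta-1+\omega}(\iota\mathbf e)(x/T^\theta).
$$

For small $T$, this function is supported in $|x|\le\frac12$, and $\mathcal E(s_0)\lesssim T^{2\omega}$. Hence the data $z(0)=\bar z(0)+w(0)$ satisfy $\rho_0>0$ and $(\rho_0-1,u_0)\in C_c^\infty$. Moreover $e^{\omega s_0}\Pi f(s_0)=\mathbf e$. Proposition 7.1 provides a local smooth solution.

*Step 2. Bootstrap.* Let $\eta\le\eta_0$. Suppose that on $[s_0,s_1]$,

$$
\mathcal E\le\eta^2,\qquad |\Pi f|\le e^{-\omega s}.
$$

Put $\mathsf N=\sup_{[s_0,s_1]}e^{\omega s}\|f\|_{\mathcal X}$. Duhamel's formula for $(1-\Pi)f$, Proposition 4.2 and (6.2) give $\mathsf N\le C+C\eta\mathsf N$. For small $\eta$ we conclude that $\mathsf N\le C_*$, with $C_*$ independent of $\eta$ and $T$.

Then (6.1) yields

$$
\mathcal E\le C(T^{2\omega}+T^b)\le\eta^2/2
$$

once $T$ is small. While $\tau$ is bounded below, $\mathcal E$ controls $\|z\|_{H^k}$ and $\|1/\rho\|_{L^\infty}$. So the solution continues, with these bounds, for as long as $|\Pi f|\le e^{-\omega s}$.

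*Step 3. Choice of $\mathbf e$.* At a time when $|\Pi f|=e^{-\omega s}$, Proposition 4.2 and (6.2) give

$$
\frac12\frac d{ds}\big(e^{2\omega s}|\Pi f|^2\big)\ge\omega'-C\big(\eta C_*+T^{b-\omega}\big)>0,
$$

provided we choose first $\eta$ and then $T$ small enough.

Suppose that every $\mathbf e$ reaches this equality at a finite first time $s_*(\mathbf e)$. By transversality and continuous dependence on the data, $s_*$ is continuous. It equals $s_0$ when $|\mathbf e|=1$. Hence

$$
\mathbf e\mapsto e^{\omega s_*}\Pi f(s_*)
$$

is a continuous retraction of the closed ball onto its boundary. This contradicts Brouwer's theorem. So for some $\mathbf e$, the bounds of Step 2 hold for all $s\ge s_0$. If $\Pi=0$, no choice is needed.

*Step 4. Asymptotics.* For this solution, $\mathcal E\le\eta^2$ and (2.6) give $|w|\lesssim\eta\Lambda^{-\mu}$. The background has sound speed $\bar c\asymp\Lambda^{-\mu}$ and density $\bar\rho\asymp\Lambda^{-a/\theta}$. Also $\rho/\bar\rho=(1+h\varphi/\bar c)^{1/h}$, which is read as $e^\varphi$ if $h=0$. Together with (2.4), this proves Theorem 1.1(a).

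Finally, $\|f\|_{\mathcal X}\le C_*\tau^\omega$ implies that $f\to0$ locally uniformly. This proves Theorem 1.1(b). ∎

## 7. Local well-posedness

We used the following standard fact.

**Proposition 7.1.** *Let $2\le m<3$ and $k\ge12$. Data $z_0\in H^\infty(\mathbb R^3)$ with $\inf\rho_0>0$ generate a unique maximal solution $z\in C([0,T_{\max});H^\infty)$, which depends continuously on the data. If $T_{\max}<\infty$, then $\|z\|_{H^k}+\|1/\rho\|_{L^\infty}$ is unbounded.*

*Proof.* For $n\ge k$, repeat Step 2 of Proposition 5.1 at order $n$, without weights or cutoffs, using Moser's inequalities for products and compositions. Together with the symmetric hyperbolic estimate, this gives

$$
\frac d{dt}\|z\|_{H^n}^2+c\|u\|_{H^{n+\varsigma}}^2\le C\|z\|_{H^n}^2 .
$$

The constants depend only on $n$, $\|z\|_{H^k}$ and $\inf\rho$. The same estimate holds for the Friedrichs approximations. Existence and the continuation criterion follow.

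For two solutions, multiply the difference of the equations by $\rho_1(z_1-z_2)$. Both viscous operators are monotone:

$$
\int\big(\mathcal V(u_1)-\mathcal V(u_2)\big)\cdot(u_1-u_2)\le0 .
$$

All other terms are $O(\|z_1-z_2\|_{L^2}^2)$. Grönwall's inequality gives uniqueness and stability in $L^2$. Interpolation with the higher bounds gives continuous dependence in every $H^n$. ∎
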